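\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{Minimax Rates for Quantum Entropy Estimation under Fixed
Measurements, with a Near-Cubic Adaptive Lower Bound}
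\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the minimax mean squared error for estimating the von Neumann
entropy of a state on $\C^d$ from $n$ outcomes of an optimal fixed
measurement. For all $d\ge3$ and $n\ge1$ it is, up to universal constants,
\[
 \log^2\!\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right)
 +\frac dn\log^2\!\left(1+\frac nd\right).
\]
The lower bound holds for every fixed measurement, whatever its frame spread.
Every exact projective $3$-design attains it, including the Haar covariant
and global Clifford measurements. Every exact $2$-design attains it when
$\log n\le d^{1/10}$. Fixed accuracy therefore takes $\Theta(d^3/\log^4d)$
observations, which closes the gap between $d^2$ and $d^3\log^3d$ left by Song.
We also prove that arbitrary adaptive single-copy protocols need
$\Omega(d^3/\log^5d)$ copies, both for the entropy and for the spectrum.
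This is within one factor of $\log d$ of the upper bounds. Earlier lower
bounds for these fixed-accuracy problems were at most quadratic in $d$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The von Neumann entropy $S(\rho)=-\tr(\rho\log\rho)$ depends on a state
$\rho$ on $\C^d$ only through its $d$ eigenvalues. How much easier it is to
estimate than $\rho$ itself depends on the available measurements. With
collective measurements, fixed accuracy takes order $d^2/\log^4d$ copies
\cite{Wang2026,CGW2026}. Classical-shadow experiments \cite{HKP2020} are more
restrictive, since their data are independent draws from a single rank-one
positive operator-valued measure (POVM).

For that experiment, Song \cite{Song2026} proved a risk lower bound of order
$\log^2\{d^2/(\kappa_\nu n)\}$ for $n\lesssim d^2/\kappa_\nu$, where
$\kappa_\nu\in[1,d+1]$ is the frame spread of the POVM $\nu$. For the Haar
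covariant measurement and finite equal-weight $2$-designs, the same paper
placed the sample size for fixed accuracy between orders $d^2$ and
$d^3\log^3d$, and left the intermediate range open.

This paper settles that question. Put
\begin{equation}
 \psi_{n,d}=\log\!\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right),
 \qquad
 \varphi_{n,d}=\sqrt{\frac dn}\,\log\!\left(1+\frac nd\right).
 \label{eq:rates}
\end{equation}
Our main result is that every fixed POVM has minimax risk at least a constant
times $\psi_{n,d}^2+\varphi_{n,d}^2$, and that every exact $3$-design achieves
this order. The second term was obtained as a lower bound in
\cite{SongLocal2026}. The first is new, and it dominates unless
$\log n\gtrsim d/\log^2d$. For every exact $2$-design, the sample size for
fixed accuracy is of order $d^3/\log^4d$.

At the cost of one logarithm, the fixed-accuracy lower bound extends to
protocols that choose each measurement from earlier outcomes and shared
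randomness. It also applies to spectrum estimation. For that problem,
Pelecanos, Tan, Tang and Wright \cite{PTTW2025} gave numerical evidence that
single-copy protocols can save only a subpolynomial factor over the $d^3$
copies of tomography. We prove that this is so. Bakshi, Singh and Tan
\cite{BST2026} obtained the upper bound $O(d^3/\log^4d)$ at fixed accuracy
and conjectured that it is optimal. Our bound confirms this up to a factor
$\log d$.

The lower bounds compare two weighted Wishart priors, joined by a path along
which the first $\Theta(\log d)$ power sums of the weights stay constant.
This interpolation scheme is due to Liu \cite{Liu2026}, who used it for state
moments of fixed order with $n=o(d)$ copies. We carry it to nearly cubic
sample sizes through an exact remainder formula and operator-norm estimates.
The upper bounds use an unbiased estimator of a high-degree trace polynomial,
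in the manner of \cite{JVHW2015,WuYang2016,CGW2026,BST2026}.

Section~\ref{sec:model} sets up the experiments, Section~\ref{sec:results}
states the results and outlines the arguments, and
Section~\ref{sec:discussion} compares them with earlier work. All proofs
appear in the Supplementary Material.

\section{Fixed and adaptive rank-one measurements}
\label{sec:model}

We follow the notation of \cite{Song2026}. The density matrices on $\C^d$
form the set $\Theta_d$, and $\HH_d$ denotes the Hermitian matrices with
$\langle A,B\rangle=\tr(AB)$. The operator, Frobenius and trace norms are
$\norm\cdot$, $\norm\cdot_F$ and $\norm\cdot_1$. The letters $c,C$ denote
positive universal constants that may change from line to line.

A rank-one POVM is described by a probability measure $\nu$ on unit vectors
$z\in\C^d$ whose projectors $P_z=zz^*$ satisfy
\begin{equation}
 \int P_z\,\nu(\dd z)=I/d .
 \label{eq:norm}
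\end{equation}
Its outcome has $\nu$-density $p_\rho(z)=d\tr(\rho P_z)$. In the
\emph{fixed} experiment, $Z_1,\dots,Z_n$ are independent with this density,
and the minimax risk is
\[
 R^*_{n,d}(\nu)=\inf_{\widehat S}\sup_{\rho\in\Theta_d}
 \E_\rho\{\widehat S-S(\rho)\}^2 .
\]
In an \emph{adaptive single-copy protocol}, copy $i$ is measured with a POVM
$\nu_i$ that satisfies \eqref{eq:norm} and depends measurably on a random
seed and on $Z_1,\dots,Z_{i-1}$. Let $R^{\rm ad}_{n,d}$ be the minimax risk
when the infimum also runs over these protocols. Any POVM can be simulated
from a rank-one POVM by decomposing its effects spectrally, so the rank-one
restriction loses nothing in the lower bounds.

The measure $\nu$ is an exact projective $t$-design if
$\int P_z^{\otimes t}\,\nu(\dd z)$ equals its value under Haar measure. The
Haar covariant measurement is a design of every order, and the global
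Clifford measurement is a $3$-design \cite{Zhu2017}. We use the following
standard facts about the shadow $Y_z=(d+1)P_z-I$; see \cite{HKP2020}.

\begin{lemma}
\label{lem:shadow}
Let $\rho\in\Theta_d$ and $A\in\HH_d$.
\begin{enumerate}
\item[(i)] For an exact $2$-design, $\E_\rho Y_Z=\rho$,
$\E_\rho Y_Z^2\preceq2dI$, and
$\int\langle A,Y_z\rangle^2\,\nu(\dd z)\le2\norm A_F^2$.
\item[(ii)] For an exact $3$-design,
$\Var_\rho\langle A,Y_Z\rangle\le3\norm A_F^2$.
\end{enumerate}
\end{lemma}

\section{Main results}
\label{sec:results}

Throughout this section $d\ge3$ and $n\ge1$ are arbitrary unless stated
otherwise, and $\psi_{n,d},\varphi_{n,d}$ are as in \eqref{eq:rates}.

\begin{theorem}
\label{thm:lower}
Every rank-one POVM $\nu$ satisfies
\[
 R^*_{n,d}(\nu)\ge c\,(\psi_{n,d}^2+\varphi_{n,d}^2).
\]
\end{theorem}

For $n\le d^2$ the right side is of order $\log^2d$. Up to the value of the
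constant, the theorem thus contains the main bound of \cite{Song2026} and
removes its dependence on the frame spread.

\begin{theorem}
\label{thm:upper}
\leavevmode
\begin{enumerate}
\item[(i)] If $\nu$ is an exact $3$-design, then
$R^*_{n,d}(\nu)\le C(\psi_{n,d}^2+\varphi_{n,d}^2)$.
\item[(ii)] If $\nu$ is an exact $2$-design, then
$R^*_{n,d}(\nu)\le C(\psi_{n,d}^2+d^{5/2}n^{-1}\log^4n)$.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:rate}
For every exact $3$-design,
$R^*_{n,d}(\nu)\asymp\psi_{n,d}^2+\varphi_{n,d}^2$. For every exact
$2$-design, $R^*_{n,d}(\nu)\asymp\psi_{n,d}^2$ whenever $\log n\le d^{1/10}$,
and for every $\tau>0$,
\[
 c_\tau\frac{d^3}{\log^4d}\le\min\{n\ge1:R^*_{n,d}(\nu)\le\tau\}
 \le C_\tau\frac{d^3}{\log^4d},
\]
where $c_\tau,C_\tau>0$ depend only on $\tau$.
\end{corollary}

The term $\psi_{n,d}^2$ is of order $\log^2\{d^3/(n\log^4d)\}$ well below the
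critical sample size $d^3/\log^4d$, and of order $d^3/(n\log^4d)$ above it.
The next two results drop the assumption of a fixed measurement.

\begin{theorem}
\label{thm:adaptive}
Adaptive single-copy protocols satisfy
\[
 R^{\rm ad}_{n,d}\ge c\log^2\!\left(1+\frac{d^3}{n\log^5d}\right).
\]
\end{theorem}

In particular, for fixed $a>0$ and $n\le d^{3-a}$, no single-copy protocol
improves on the order $\log^2d$ achieved by ignoring the data.

\begin{proposition}
\label{prop:spectrum}
Let $d\ge C$. An adaptive single-copy protocol that estimates the sorted
spectrum of every $\rho\in\Theta_d$ within total variation distance $1/25$,
with probability at least $2/3$, uses at least $c\,d^3/\log^5d$ copies.
\end{proposition}

We now outline the proofs. Let $D=\lfloor d/2\rfloor$ and
$K=\lceil4\log D\rceil$. The hard states are affine functions of
$W_x=\sum_jx_jg_jg_j^*$, where $x$ is a probability vector and the $g_j$ are
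independent complex Gaussian vectors with covariance $I/D$. We construct a
path $x(t)$ whose first $K$ power sums are constant, whose entries are at most
$\lambda\asymp MK^2/D$, and whose endpoints differ in Shannon entropy by
$\frac12\log M-O(1)$. For a smooth function $f$, Gaussian integration by parts
then gives
\begin{equation}
 \frac{\dd}{\dd t}\E f(W_{x(t)})
 =\sum_j\dot x_j\left(\frac{x_j}D\right)^{K}
 \E\bigl\{g_j^*\,\nabla^{K+1}f(W_{x(t)})\,g_j\bigr\},
 \label{eq:remainder}
\end{equation}
where $\nabla^{k}$ is the $k$th matrix power of the gradient operator.

We take $f$ to be the acceptance probability of a test. The likelihood is a
product of affine factors, so $\nabla^kf$ is bounded by the $k$th moment of
the norm of a matrix martingale. That norm is of order $\sqrt{nd\log d}$ for
adaptive protocols. For a fixed POVM we delete from the prior the few
directions that the POVM measures well, and the relevant scale falls to
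$\sqrt{nd}$. In that case \eqref{eq:remainder} is negligible once
$\lambda\sqrt{nd}\le cD$, which permits
$M\asymp d^{3/2}/(\sqrt n\log^2d)$.

For the upper bound, we approximate $-x\log x$ by a polynomial of degree of
order $(n/d)^{1/4}\log d$. We bound the variance of its U-statistic by
evaluating the polynomial at a complex Gaussian perturbation of $\rho$.

\section{Discussion}
\label{sec:discussion}

\paragraph{Relation to fixed-measurement bounds}
The argument of \cite{Song2026} tests $I/d$ against a mixture of low-rank
states. Mixedness testing with fixed measurements has complexity of order
$d^2$ at constant distance \cite{LiuAcharya2024}, so a comparison with $I/d$
cannot reach the cubic scale. Here both hypotheses are mixtures. The bound of
order $\varphi_{n,d}^2$ was proved in \cite{SongLocal2026} for $d\ge C$ and
$n\ge Cd$. We include a two-point version of its rotation-averaging argument
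to cover all $d\ge3$. That paper also found the local rate on small balls
around $I/d$ and left a matching global upper bound open. An extension of the
local rate to radius $1/(4d)$, for $n\gtrsim d^3\log d$, is reported in
\cite{Senge2026}.

\paragraph{Relation to earlier methods}
Moment matching and polynomial approximation for entropy come from
\cite{JVHW2015,WuYang2016}. From Liu \cite{Liu2026} we take the weighted
Gaussian prior with a smooth cutoff, the moment-preserving interpolation, and
the use of products of martingale scores with distinct indices. Liu's
analysis expands the likelihood in a series on records with
$\norm{\sum_iP_{Z_i}}=O(1)$, a condition that forces $n=O(d)$.
Formula~\eqref{eq:remainder} has a single order and needs no restriction on
the record. The path in Lemma~\ref{lem:path}, the score estimates at
logarithmic order, and the deletion of well-measured directions are the other
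additions. Bounding the variance of a high-degree estimator through its
Hoeffding decomposition follows \cite{CGW2026,BST2026}. The single-copy
algorithm of \cite{BST2026} measures a projector learned from earlier copies,
whereas Theorem~\ref{thm:upper} never changes the measurement. The sharp
power of $\log d$ in both fixed-measurement theorems relies on the matrix
moment inequality of \cite{BBvH2023}.

\paragraph{Scope}
The constants are universal, but the proofs give poor numerical values. We
make no claim about the running time of the estimator. For adaptive protocols
at fixed accuracy, a factor $\log d$ remains between
Theorem~\ref{thm:adaptive} and Corollary~\ref{cor:rate}, and we do not
determine the adaptive rate at vanishing error. For $2$-designs that are not
$3$-designs, we claim sharpness only when $\log n\le d^{1/10}$.

\paragraph{Relation to collective experiments}
After the $d^{2-o(1)}$ lower bound of \cite{FOW2026}, the collective
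complexity at error $\varepsilon$ and constant success probability was shown
in \cite{Wang2026,CGW2026} to be of order
\[
 \frac{d^2}{\varepsilon\log^2d\,(1+\varepsilon\log^2d)}
 +\frac{\log^2d}{\varepsilon^2}.
\]
To our knowledge, collective lower bounds were also the best available for
adaptive single-copy entropy and spectrum estimation at fixed accuracy; for
the spectrum, see \cite[Table~1]{BST2026}. Our lower bounds rest on a testing
inequality, so for large $d$ they also hold at constant success probability.
At fixed accuracy, restricting to a fixed measurement therefore costs a
factor of order exactly $d$, and adaptivity can recover at most a factor of
order $\log d$.

\clearpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\renewcommand{\theHsection}{supp.\arabic{section}}
\renewcommand{\theHequation}{supp.\arabic{equation}}

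\begin{center}
{\Large\bfseries Supplementary Material}
\end{center}

All logarithms are to base $e$. We write $(n)_k=n(n-1)\cdots(n-k+1)$, and
$\sum_{\ne}$ denotes a sum over ordered tuples of distinct indices in
$\{1,\dots,n\}$. The Shannon entropy of a probability vector $x$ is $H(x)$.

\section{Shadow moments and Gaussian comparison}
\label{s:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:shadow}]
For a $2$-design,
\begin{equation}
 \int\tr(AP_z)\tr(BP_z)\,\nu(\dd z)=\frac{\tr A\tr B+\tr(AB)}{d(d+1)}.
 \label{s:design}
\end{equation}
Hence $\E_\rho P_Z=(I+\rho)/(d+1)$ and $\E_\rho Y_Z=\rho$. Since
$Y_z^2=(d^2-1)P_z+I$, we get $\E_\rho Y_Z^2=(d-1)(I+\rho)+I\preceq2dI$. Also,
$\int\langle A,Y_z\rangle^2\dd\nu=\{(d+1)\tr A^2-(\tr A)^2\}/d$. For (ii) we
may assume $\tr A=0$, because $\tr Y_z=1$. The Haar third moment then gives
\[
 \E_\rho\langle A,Y_Z\rangle^2
 =\frac{d+1}{d+2}\{\tr A^2+2\tr(\rho A^2)\}\le3\tr A^2.\qedhere
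\]
\end{proof}

The covariance of a random $Y\in\HH_m$ is the operator $\Sigma$ on $\HH_m$
with $\langle A,\Sigma A\rangle=\Var\langle A,Y\rangle$. For an orthonormal
basis $(E_a)$ of $\HH_m$, put
$\mathsf v(\Sigma)=\sum_{a,b}\langle E_a,\Sigma E_b\rangle E_aE_b$. This map is
linear and independent of the basis. Diagonalizing its argument shows that it
preserves the semidefinite order. Moreover,
$\mathsf v(\Sigma)=\E(Y-\E Y)^2$ and $\mathsf v(\Id)=mI$.

The \emph{Gaussian model} of $\Sigma$ is $G=(X+iX')/\sqrt2$, where $X,X'$ are
independent centered Gaussian elements of $\HH_m$ with covariance $\Sigma$.

\begin{lemma}
\label{lem:norm}
If $m\ge3$, $\norm{\mathsf v(\Sigma)}\le\beta^2$ and
$\norm\Sigma\le\beta^2/\log^3m$, then for every $q>0$,
\[
 (\E\norm G^q)^{1/q}\le C\beta(1+q/\log m).
\]
\end{lemma}

\begin{proof}
Theorem~2.7 and Lemma~2.5 of \cite{BBvH2023} give, for all integers $p\ge1$,
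\[
 (\E\,m^{-1}\tr X^{2p})^{1/2p}\le2\norm{\mathsf v(\Sigma)}^{1/2}
 +2p^{3/4}\bigl(\norm{\mathsf v(\Sigma)}\norm\Sigma\bigr)^{1/4}.
\]
The right side is at most $2\beta\{1+(p/\log m)^{3/4}\}$. Take
$p=\lceil q+\log m\rceil$, so that $m^{1/2p}\le\sqrt e$, and use
$\norm G\le\norm X+\norm{X'}$.
\end{proof}

\begin{lemma}
\label{lem:wick}
Let $Y_1,\dots,Y_n\in\HH_m$ be independent and centered with common covariance
$\Sigma$. Let $T$ be a symmetric complex $k$-linear map from matrices to a
finite-dimensional Hilbert space with norm $|\cdot|$. Then
\[
 \E\Bigl|\sum_{\ne}T(Y_{i_1},\dots,Y_{i_k})\Bigr|^2
 =(n)_k\,\E|T(G,\dots,G)|^2 .
\]
\end{lemma}

\begin{proof}
Let $(E_a)$ be an eigenbasis of $\Sigma$ with eigenvalues $e_a$, and put
\[
 Q=\sum_{a_1,\dots,a_k}e_{a_1}\cdots e_{a_k}|T(E_{a_1},\dots,E_{a_k})|^2 .
\]
Terms with different index sets are orthogonal, each has second moment $Q$,
and each set occurs $k!$ times. The left side is therefore $(n)_kk!\,Q$. The
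coordinates of $G$ are independent circular complex Gaussians with variances
$e_a$, so Wick's formula gives $\E|T(G,\dots,G)|^2=k!\,Q$.
\end{proof}

\section{A path with constant power sums}
\label{s:path}

In Sections~\ref{s:path}--\ref{s:lower}, unless stated otherwise,
$D=\lfloor d/2\rfloor$ exceeds a large universal constant, and
\[
 K=\lceil4\log D\rceil,\qquad 1\le M\le D^{1/5},\qquad
 \lambda=16MK^2/D\le D^{-3/4}.
\]
All $O(\cdot)$ and $o(\cdot)$ terms refer to $D\to\infty$ and are uniform in
the other parameters.

\begin{lemma}
\label{lem:path}
There is a continuous, piecewise $C^1$ path $x(t)$, $0\le t\le1$, of
probability vectors in $[0,\lambda]^D$ with the following properties.
\begin{enumerate}
\item[(a)] $\sum_jx_j(t)^r$ is constant for $1\le r\le K$, and
$\int_0^1\sum_j|\dot x_j|\,\dd t\le D$.
\item[(b)] $H(x(1))-H(x(0))\ge\frac12\log M-C$.
\item[(c)] The vector $x(0)$ has at most $2D/M$ nonzero entries. The entries
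of $x(1)$ that do not exceed $5/D$ have sum at least $\frac12-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: two quadrature rules.} Let $\ell=\lambda/2$,
$J_1=\{-K+1,\dots,K\}$ and $J_0=J_1-\frac12$. For $j\in J_0\cup J_1$ put
\[
 y_j=\frac4D\Bigl(1+MK^2\sin^2\frac{\pi j}{2K}\Bigr)\in[4/D,\ell],\qquad
 w_j=\frac{\sin^2(\pi j/2)}{2K^2\sin^2\{\pi j/(2K)\}},\qquad w_0=\frac12 .
\]
Here $2Kw_j$ is the value at $\theta=\pi j/K$ of the Fej\'er kernel
$\sin^2(K\theta/2)/\{K\sin^2(\theta/2)\}$, a trigonometric polynomial of
degree $K-1$ and mean one. An average over $2K$ equally spaced angles is exact
for trigonometric polynomials of degree at most $2K-1$. Hence
\begin{equation}
 \sum_{J_0}w_j=\sum_{J_1}w_j=1,\qquad
 \sum_{J_0}w_jq(y_j)=\sum_{J_1}w_jq(y_j)\quad\text{if }\deg q\le K .
 \label{s:quad}
\end{equation}
For $j\ne0$ we have $|j|\le K|\sin\{\pi j/(2K)\}|\le\pi|j|/2$. Thus
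$w_j\le1/(2j^2)$ and $Mj^2\le Dy_j/4\le7Mj^2$, and it follows that
\begin{equation}
 \sum_{J_0}w_j\log\frac{Dy_j}4=\log M+O(1),\qquad
 \sum_{J_1}w_j\log\frac{Dy_j}4=\frac12\log M+O(1).
 \label{s:gap}
\end{equation}

\emph{Step 2: a path with small moment errors.} Let $m=\lceil\sqrt D\rceil$.
A batch of type $b\in\{0,1\}$ consists of $\lfloor w_j/(my_j)\rfloor$ entries
equal to $y_j$ for each $j\in J_b$, padded with zeros to length
$\lfloor D/(4m)\rfloor$. Start with $m$ batches of type $0$. Convert them to
type $1$ one after another, each by linear interpolation.

For $1\le r\le K$ let $q_r(y)=1-T_r(1-2y/\ell)$, where $T_r$ is the Chebyshev
polynomial. These polynomials map $[0,\ell]$ into $[0,2]$, and they span the
polynomials of degree at most $K$ that vanish at zero. Let $\Delta_r(t)$ be
the change, up to time $t$, in the sum of $q_r$ over all batch entries. Apply
\eqref{s:quad} to $q_r(y)/y$ and allow for rounding. Each completed conversion
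changes this sum by at most $4K$. The conversion in progress changes it by at
most $D/(2m)$. Therefore $|\Delta_r(t)|\le CK\sqrt D$.

\emph{Step 3: exact correction.} Let $L=\lceil D^{3/5}\rceil$. For
$1\le l\le K$, add $L$ entries equal to $\ell\sin^2(\vartheta_l/2)$. The sum
of $q_r$ over the added entries is $L\{K-r\Phi_r(\vartheta)\}$, where
\[
 \Phi_r(\vartheta)=\frac1r\sum_{l=1}^K\cos(r\vartheta_l).
\]
At $\vartheta^0_l=\pi l/(K+1)$, the Jacobian $(-\sin r\vartheta^0_l)_{r,l}$ of
$\Phi$ is $\varsigma=\sqrt{(K+1)/2}$ times an orthogonal matrix. On the
Euclidean ball of radius $1/(4K)$ about $\vartheta^0$, the Jacobian changes in
norm by at most $K^{3/2}/(4K)\le\varsigma/2$. By the contraction proof of the
inverse function theorem, $\Phi$ has a $C^1$ inverse on the open ball of
radius $\varsigma/(8K)$ about $\Phi(\vartheta^0)$, with Lipschitz constant at
most $2/\varsigma\le1$. The vector $(\Delta_r(t)/(rL))_r$ has norm
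$O(KD^{-1/10})<\varsigma/(8K)$. We can thus define $\vartheta(t)$ by
\[
 \Phi_r(\vartheta(t))=\Phi_r(\vartheta^0)+\frac{\Delta_r(t)}{rL},
 \qquad1\le r\le K .
\]
The sum of each $q_r$ over all entries is now constant, and hence so are the
first $K$ power sums.

\emph{Step 4: normalization and the remaining claims.} There are at most
$D/4+KL\le D$ entries, which we pad with zeros to length $D$. At an endpoint,
rounding and Step~3 alter the ideal multiplicities $w_j/y_j$ by $O(KL)$
entries of size at most $\ell$, and $KL\ell=O(D^{-1/6})$. The total mass,
which is constant, is therefore $1+O(D^{-1/6})$. Divide by it to obtain
$x(t)\in[0,\lambda]^D$. The same count gives
$H(x(b))=-\sum_{J_b}w_j\log y_j+o(1)$, so (b) follows from \eqref{s:gap}.

Before normalization, the batch entries have total variation at most $2$.
Since $|q_r'|\le2r^2/\ell$ on $[0,\ell]$, the curve $\vartheta$ has Euclidean
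length at most $4K^2/(\ell L)$. The added entries thus have total variation at
most $4K^{5/2}$, which completes (a). For (c), the nonzero type-$0$ entries
are at least $M/D$ and sum to at most one, while $KL\le D/M$. At $t=1$, the
entries equal to $y_0=4/D$ have mass at least $\frac12-4m/D$.
\end{proof}

\section{The priors and the interpolation bound}
\label{s:interp}

Fix a $D$-dimensional subspace $V\subset\C^d$, identified with $\C^D$, and a
measure $\omega$ on its rank-one projectors with $\int P\,\omega(\dd P)=I$.
Both are chosen in Section~\ref{s:lower}. The total mass of $\omega$ is $D$.
The operator $\cG A=\int\langle A,P\rangle P\,\omega(\dd P)$ on $\HH_D$ is
positive semidefinite and fixes $I$. Let $\cP$ be its spectral projection for
the eigenvalues larger than $\log^{-3}D$, and let $\cQ=\Id-\cP$. Then
$\cQ I=0$, so $\tr\cQ A=0$ for all $A$. For $0<\epsilon\le\frac12$ and
$W\in\HH_D$, define
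\[
 \sigma(W)=\frac ID+\frac12\cQ W,\qquad
 \rho(W)=\epsilon\,\sigma(W)\oplus\frac{1-\epsilon}{d-D}I_{V^\perp}.
\]
These are states on the open set $\Omega=\{W:\sigma(W)\succ I/(4D)\}$.

Let $g_1,\dots,g_D$ be independent circular complex Gaussian vectors with
covariance $I/D$, and let $v_j=g_j/|g_j|$. Put $W_x=\sum_jx_jg_jg_j^*$ and
$\tau_x=\sum_jx_jv_jv_j^*$.

\begin{lemma}
\label{lem:typical}
For each probability vector $x\in[0,\lambda]^D$ there is an event $\cE_x$ of
probability at least $1-\exp(-D^{1/9})$ on which
\[
 \sigma(W_x)\succeq\frac I{3D},\qquad
 \norm{\sigma(W_x)-\tfrac12(I/D+\tau_x)}_1\le D^{-1/4},\qquad
 \Bigl\|\sum_jv_jv_j^*\Bigr\|\le10,
\]
and $|S(\sigma(W_x))-\frac12\log D-\frac12H(x)|\le C$.
\end{lemma}

\begin{proof}
With $\overline W=W_x-I/D$ we have
$\sigma(W_x)=\frac12(I/D+W_x)-\frac12\cP\overline W$. Let
$B_P=\cG^{-1}\cP P$, where the inverse is taken on the range of $\cP$. Then
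$\norm{B_P}_F\le\log^3D$ and
\[
 \cP\overline W=\int\langle\overline W,B_P\rangle P\,\omega(\dd P).
\]
For a unit vector $e$, the measure $(e^*Pe)\,\omega(\dd P)$ has mass one.
Apply Jensen's inequality to each vector of an eigenbasis of
$\cP\overline W$ and sum. For even $q$ this gives
$\tr(\cP\overline W)^q\le\int\langle\overline W,B_P\rangle^q\,\omega(\dd P)$.

For fixed $B$, the variable $\langle\overline W,B\rangle$ is a centered
quadratic polynomial in Gaussians, with variance
$D^{-2}\norm B_F^2\sum_jx_j^2\le D^{-11/4}\norm B_F^2$. By Gaussian
hypercontractivity, its $L^q$ norm is at most $q$ times its $L^2$ norm. Hence
\[
 \PP\bigl(\|\cP\overline W\|>D^{-5/4}\bigr)
 \le D\,(qD^{-1/8}\log^3D)^q\le De^{-q}
 \qquad\text{for }q=2\lceil D^{1/9}\rceil .
\]
Standard Gaussian bounds give $\max_j\bigl||g_j|^2-1\bigr|\le D^{-1/4}$ and
$\|\sum_jg_jg_j^*\|\le9$, except with probability $e^{-c\sqrt D}$. Let
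$\cE_x$ be the intersection of these three events. The three displayed claims
of the lemma follow.

By the Fannes--Audenaert inequality \cite{Audenaert2007}, the entropies of
$\sigma(W_x)$ and $\frac12(I/D+\tau_x)$ differ by $o(1)$. The latter entropy
exceeds $\frac12\log D+\frac12S(\tau_x)$ by an amount in $[0,\log2]$. Also
$S(\tau_x)\le H(x)$, since $\tau_x$ is a mixture of pure states.

For the reverse bound, keep only the indices with $x_j>0$. Let $X$ be the
diagonal matrix of these weights and $\Gamma$ the Gram matrix of the
corresponding $v_j$, which is almost surely invertible. The matrix
$\tau'=X^{1/2}\Gamma X^{1/2}$ has the same nonzero spectrum as $\tau_x$, has
diagonal $x$, and satisfies $\tau'\preceq10X$. Operator monotonicity of the
logarithm gives $S(\tau_x)\ge-\tr\{\tau'\log(10X)\}=H(x)-\log10$.
\end{proof}

Let $(E_a)$ be an orthonormal basis of $\HH_D$, and let $\partial_a$ be the
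derivative in direction $E_a$. For a scalar or matrix-valued function $\Psi$,
put $\nabla\Psi=\sum_aE_a\,\partial_a\Psi$. Thus
\[
 \nabla^kf=\sum_{a_1,\dots,a_k}E_{a_1}\cdots E_{a_k}\,
 \partial_{a_1}\cdots\partial_{a_k}f .
\]
From now on $k=K+1$ and $\Lambda=D/(e\lambda)$, so that
$D^{7/4}/e\le\Lambda\le D^2$.

\begin{proposition}
\label{prop:interp}
Let $h:\Omega\to[0,1]$ be smooth. Suppose that, throughout $\Omega$,
\begin{equation}
 \|\nabla^kh\|\le\Lambda^k,\qquad
 |\partial_{a_1}\cdots\partial_{a_j}h|\le(D\Lambda)^j
 \quad\text{for all }j\le k\text{ and }a_1,\dots,a_j .
 \label{s:hyp}
\end{equation}
Then the endpoints of the path in Lemma~\ref{lem:path} satisfy
\[
 \bigl|\E\{h(W_{x(1)})\one_{\cE_{x(1)}}\}
 -\E\{h(W_{x(0)})\one_{\cE_{x(0)}}\}\bigr|\le3/D .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a cutoff.} Let $\Omega_0=\{W:\sigma(W)\succeq I/(3D)\}$. Its open
Frobenius neighborhood of radius $1/(6D)$ lies in $\Omega$. Put
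$\delta=1/(13kD^2)$. Convolve the indicator of the $1/(12D)$-neighborhood of
$\Omega_0$ with $k$ copies of a product density on $[-\delta,\delta]^{D^2}$,
each factor being a rescaling of one fixed smooth density. The resulting
function $\chi$ takes values in $[0,1]$, equals one near $\Omega_0$, and is
supported in $\Omega$. Placing each derivative on a different copy bounds its
partial derivatives of order $j\le k$ by $(C/\delta)^j$.

Extend $f=\chi h$ by zero to $\HH_D$. By \eqref{s:hyp} and the Leibniz rule,
all derivatives of $f$ up to order $k$ are bounded, and
$\|\nabla^kf\|\le D^{Ck}$ everywhere. On $\Omega_0$ we have
$\|\nabla^kf\|\le\Lambda^k$. Since $\E|g_j|^2=1$ and $\E|g_j|^4\le2$,
Lemma~\ref{lem:typical} and the Cauchy--Schwarz inequality give
\begin{equation}
 \bigl|\E\{g_j^*\nabla^kf(W_x)g_j\}\bigr|
 \le\Lambda^k+\sqrt2\,D^{Ck}\exp(-D^{1/9}/2)\le2\Lambda^k
 \label{s:rem}
\end{equation}
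at every point $x$ of the path.

\emph{Step 2: integration by parts.} Write $g=g_j$, with coordinates $g(u)$.
In Wirtinger notation, Gaussian integration by parts reads
$\E\{\overline{g(u)}\,F\}=D^{-1}\E\{\partial F/\partial g(u)\}$. Moreover,
$\partial\langle E_a,W_x\rangle/\partial g(u)=x_j(g^*E_a)(u)$. Let $\Psi$ be a
bounded matrix-valued function with bounded derivatives. Taking
$F=(\Psi(W_x)g)(u)$ and summing over $u$ yields
\[
 \E\{g_j^*\Psi(W_x)g_j\}
 =\frac1D\E\tr\Psi(W_x)+\frac{x_j}D\E\{g_j^*\nabla\Psi(W_x)g_j\}.
\]
Start from $\partial_{x_j}\E f(W_x)=\E\{g_j^*\nabla f(W_x)g_j\}$ and apply
this identity $K$ times:
\[
 \partial_{x_j}\E f(W_x)
 =\sum_{r=1}^K\frac{x_j^{r-1}}{D^r}\E\tr\nabla^rf(W_x)
 +\Bigl(\frac{x_j}D\Bigr)^K\E\{g_j^*\nabla^kf(W_x)g_j\}.
\]
The traces do not depend on $j$, and $\sum_j\dot x_jx_j^{r-1}=0$ for
$r\le K$. Multiplying by $\dot x_j$ and summing proves \eqref{eq:remainder}.

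\emph{Step 3: integration along the path.} By \eqref{eq:remainder},
\eqref{s:rem} and Lemma~\ref{lem:path}(a),
\[
 |\E f(W_{x(1)})-\E f(W_{x(0)})|
 \le2D(\lambda/D)^K\Lambda^{K+1}=2D\Lambda e^{-K}\le2/D .
\]
Finally, $0\le f\le1$, and $f(W_x)=h(W_x)$ on $\cE_x$.
\end{proof}

\section{Proofs of the lower bounds}
\label{s:lower}

Let $\mathsf T\in[0,1]$ be a function of the record of a protocol, and put
$h(W)=\E_{\rho(W)}\mathsf T$. The likelihood of the record, relative to its
law under $I/d$, is $\prod_ip_{\rho(W)}(Z_i)$. This also holds for adaptive
protocols, since the rule that selects $\nu_i$ does not depend on the state.

Fix $W\in\Omega$, write $p=p_{\rho(W)}$, and let $u$ be the orthogonal
projection of $z$ onto $V$. Then $p>0$ and
\begin{equation}
 p(z)\ge\frac{d\epsilon|u|^2}{4D},\qquad p(z)\ge\frac{1-|u|^2}2 .
 \label{s:density}
\end{equation}
Define the score $s(z)=d\epsilon\,\cQ(uu^*)/\{2p(z)\}$, and let $s_i=s(Z_i)$.
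Under $\rho(W)$, its conditional mean given the past is
$\frac\epsilon2\cQ I=0$. Each likelihood factor is affine in $W$ and can be
differentiated only once. Therefore $h$ is a polynomial, and
\begin{equation}
 \partial_{a_1}\cdots\partial_{a_j}h
 =\E_{\rho(W)}\Bigl\{\mathsf T\sum_{\ne}\prod_{l=1}^j
 \langle E_{a_l},s_{i_l}\rangle\Bigr\},\qquad
 \nabla^kh=\E_{\rho(W)}\Bigl\{\mathsf T\sum_{\ne}s_{i_1}\cdots s_{i_k}\Bigr\}.
 \label{s:score}
\end{equation}
In the next two lemmas, $c_0>0$ is a sufficiently small universal constant.

\begin{lemma}[Adaptive protocols]
\label{lem:adaptive}
Let $V$ be arbitrary and let $\omega$ be $D$ times Haar measure. If
$\epsilon M^2\le c_0d^3/(n\log^5d)$, then \eqref{s:hyp} holds for every
adaptive protocol and every $\mathsf T$.
\end{lemma}

\begin{proof}
Here $\cG$ acts as $1/(D+1)$ on trace-zero matrices, so
$\cQ A=A-\tr(A)I/D$. With $P=uu^*/|u|^2$, the score is
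$d\epsilon|u|^2(P-I/D)/(2p)$, and it vanishes if $u=0$. By \eqref{s:density},
$\norm{s_i}\le2D$. Since $\int P\,d|u|^2\,\nu_i(\dd z)=I$, the same bound gives
\[
 \E(s_i^2\mid\text{past})
 \preceq\epsilon D\int(P-I/D)^2\,d|u|^2\,\nu_i(\dd z)\preceq\epsilon DI .
\]

We remove the constraint of distinct indices with a Riesz product. Let
$\xi_1,\dots,\xi_n$ be independent of each other and of the record, each
distributed as $2e^{\mathrm i\theta}$, where $\theta$ has density
$(1+\cos\theta)/(2\pi)$ on $[0,2\pi)$. Then $\E\xi_i=1$ and $\E\xi_i^r=0$ for
all $r\ge2$. With $X_\xi=\sum_i\xi_is_i$, expansion of the products shows that
\[
 \sum_{\ne}s_{i_1}\cdots s_{i_k}=\E_\xi X_\xi^k,\qquad
 \sum_{\ne}\prod_{l=1}^j\langle E_{a_l},s_{i_l}\rangle
 =\E_\xi\prod_{l=1}^j\tr(E_{a_l}X_\xi).
\]
By \eqref{s:score}, $\|\nabla^kh\|\le\E\norm{X_\xi}^k$ and
$|\partial_{a_1}\cdots\partial_{a_j}h|\le D^{j/2}\E\norm{X_\xi}^j$.

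Given $\xi$, both $\sum_i(\operatorname{Re}\xi_i)s_i$ and
$\sum_i(\operatorname{Im}\xi_i)s_i$ are Hermitian martingales. Their
increments have norm at most $4D$, and their predictable quadratic variations
are at most $4n\epsilon DI$. By the matrix Freedman inequality
\cite{Tropp2011}, each has norm at least $t$ with probability at most
$2D\exp\{-t^2/(8n\epsilon D+8Dt/3)\}$. Integrating this tail and using
$k\ge\log D$ gives
\[
 (\E\norm{X_\xi}^k)^{1/k}\le C\bigl(\sqrt{kn\epsilon D}+kD\bigr).
\]
We have $kD=o(\Lambda)$ and $\Lambda=D^2/(16eMK^2)$. The right side is
therefore at most $\Lambda$ under the stated condition.
\end{proof}

\begin{lemma}[Fixed measurements]
\label{lem:fixed}
For every rank-one POVM $\nu$ there are $V$ and $\omega$ with the following
property. If $\epsilon M\le c_0d^{3/2}/(\sqrt n\log^2d)$, then \eqref{s:hyp}
holds for every $\mathsf T$ in the fixed experiment.
\end{lemma}

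\begin{proof}
For fixed $z$ and Haar-random $V$, the variable $|u|^2$ has the
$\mathrm{Beta}(D,d-D)$ law. Thus $\E(1-|u|^2)^{-2}\le C$ and
$\PP(|u|^2>3/4)\le e^{-cd}$. By the Cauchy--Schwarz inequality and Fubini's
theorem, some $V$ satisfies
\[
 \int_{|u|^2>3/4}(1-|u|^2)^{-1}\,\nu(\dd z)\le d^{-2}.
\]
Fix this $V$. Let $\omega$ be the image of the measure $d|u|^2\nu(\dd z)$
under $z\mapsto uu^*/|u|^2$. Then $\int P\,\omega(\dd P)=I$ and
$\langle A,\cG A\rangle=d\int(u^*Au)^2|u|^{-2}\,\nu(\dd z)$.

The scores are independent and centered, with a common covariance $\Sigma$.
For $|u|^2\le3/4$ we have $(1-|u|^2)^{-1}\le3|u|^{-2}$. By \eqref{s:density},
\[
 \langle A,\Sigma A\rangle
 \le\frac{d^2\epsilon^2}2\int\frac{\{u^*(\cQ A)u\}^2}{1-|u|^2}\,\nu(\dd z)
 \le\frac{d^2\epsilon^2}2\left\{\frac3d\langle\cQ A,\cG\cQ A\rangle
 +\frac{\norm A_F^2}{d^2}\right\}.
\]
Hence $\Sigma\preceq2d\epsilon^2(\cQ\cG\cQ+d^{-1}\Id)$. By the definition of
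$\cQ$, we have $\norm{\cQ\cG\cQ}\le\log^{-3}D$ and $\cQ\cG\cQ\preceq\cG$.
Also $\mathsf v(\cG)=\int P^2\,\omega(\dd P)=I$. Lemma~\ref{lem:norm}
therefore applies with $m=D$ and $\beta^2=4d\epsilon^2$, and gives
$(\E\norm G^{2k})^{1/2k}\le C\epsilon\sqrt d$.

Apply the Cauchy--Schwarz inequality in \eqref{s:score}, and then apply
Lemma~\ref{lem:wick} to the symmetrized products. This yields
\begin{align*}
 \|\nabla^kh\|&\le\bigl(n^k\E\|G^k\|_F^2\bigr)^{1/2}
 \le\sqrt D\,(C\epsilon\sqrt{nd})^k,\\
 |\partial_{a_1}\cdots\partial_{a_j}h|
 &\le\bigl(n^j\E\norm G_F^{2j}\bigr)^{1/2}\le(C\epsilon\sqrt{ndD})^j .
\end{align*}
Since $\sqrt D\le e^k$, both bounds in \eqref{s:hyp} hold when
$\epsilon\sqrt{nd}\le c\Lambda$. This follows from the stated condition.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:lower} and~\ref{thm:adaptive}]
\emph{Step 1: reduction to testing.} Let $d$ be large, and suppose that the
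condition of Lemma~\ref{lem:fixed} or Lemma~\ref{lem:adaptive} holds, as
appropriate. The difference $S(\rho(W))-\epsilon S(\sigma(W))$ does not depend
on $W$. By Lemmas~\ref{lem:path}(b) and~\ref{lem:typical}, there is a
universal $M_0\ge2$ with the following property. For $M\ge M_0$, every value
of $S(\rho(W_{x(1)}))$ on $\cE_{x(1)}$ exceeds every value of
$S(\rho(W_{x(0)}))$ on $\cE_{x(0)}$ by at least
\[
 \delta=\frac\epsilon8\log M .
\]
Suppose that an estimator has worst-case risk below $\delta^2/16$. Threshold
it at the middle of this gap. By Markov's inequality, the resulting test has
$h\ge3/4$ on $\cE_{x(1)}$ and $h\le1/4$ on $\cE_{x(0)}$. This contradicts
Proposition~\ref{prop:interp}, so the minimax risk is at least $\delta^2/16$.

\emph{Step 2: choice of parameters.} Both conditions have the form
$\epsilon M^a\le c_0y$, with
\[
 (a,y)=\Bigl(1,\frac{d^{3/2}}{\sqrt n\log^2d}\Bigr)\ \text{(fixed)},\qquad
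 (a,y)=\Bigl(2,\frac{d^3}{n\log^5d}\Bigr)\ \text{(adaptive)}.
\]
If $2c_0y\le M_0^a$, take $M=M_0$ and $\epsilon=c_0y/M_0^a$. Otherwise take
$\epsilon=1/2$ and $M=\min\{(2c_0y)^{1/a},D^{1/5}\}$. Since $y\le d^3$, both
choices give $\delta\ge c\log(1+y)$. This proves Theorem~\ref{thm:adaptive}
and the bound $c\psi_{n,d}^2$ for all $d\ge d_0$, where $d_0$ is universal.

\emph{Step 3: bounded dimension.} We use Le Cam's inequality: two states with
entropy gap $\delta$, whose record laws are within total variation $1/2$,
force risk at least $\delta^2/8$. For $3\le d<d_0$, fix a rank-one projector
$P$. Compare the states $(1-t)I/d+tP$ at $t=\frac14$ and
$t=\frac14+c/\sqrt n$. For any POVM, their outcome densities are at least
$1/2$ and differ by at most $cd_0/\sqrt n$. By the chain rule, the
Kullback--Leibler divergence between the record laws is at most $2c^2d_0^2$.
The entropy gap is of order $n^{-1/2}$. For small $c$, Pinsker's inequality
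gives risk of order at least $1/n$, which suffices for both bounds.

\emph{Step 4: the term $\varphi_{n,d}^2$.} This step adapts
\cite{SongLocal2026} and holds for all $d\ge3$. If $n<d$, then
$\varphi_{n,d}\le1\le C\psi_{n,d}$. Let $n\ge d$, and put
\[
 \rho_t=\frac tDI_V\oplus\frac{1-t}{d-D}I_{V^\perp}.
\]
For Haar-random $V$, the Beta law of $|u|^2$ gives
\[
 \E_V\chi^2(p_{\rho_1}\|p_{\rho_0})
 =\frac{d(d-D)}{D^2}\,\E\frac{|u|^4}{1-|u|^2}-1
 =\frac d{D(d-D-1)}\le\frac9d .
\]
Fix $V$ for which the divergence is at most $9/d$, and take
$t=\frac16\sqrt{d/n}$. Then $\chi^2(p_{\rho_t}\|p_{\rho_0})\le9t^2/d=1/(4n)$,
so the $n$-sample laws are within total variation $1/2$. Since $d-D\le2D$,
\[
 S(\rho_t)-S(\rho_0)\ge t\log\frac1{2t}\ge\frac{\varphi_{n,d}}{12}.
\]
Le Cam's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectrum}]
Take $\epsilon=1/2$ and $M=1000$. Lemma~\ref{lem:adaptive} applies whenever
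$n\le cd^3/\log^5d$. Let $r=\lfloor2D/M\rfloor$, and let $\norm\cdot_{(r)}$ be
the Ky Fan norm, which is the sum of the $r$ largest singular values. By
Lemma~\ref{lem:path}(c), $\|\tau_{x(0)}\|_{(r)}=1$. On $\cE_{x(1)}$, the part
of $\tau_{x(1)}$ with weights at most $5/D$ has operator norm at most $50/D$,
and the rest has trace at most $\frac12+o(1)$. Hence
$\|\tau_{x(1)}\|_{(r)}\le0.6+o(1)$.

By Lemma~\ref{lem:typical}, the sorted spectra of $\sigma(W_{x(0)})$ and
$\sigma(W_{x(1)})$ on their respective events are at total variation distance
at least $0.2-o(1)\ge1/6$. The $\ell_1$ distance between two sorted spectra is
$\int_0^\infty|N_0(t)-N_1(t)|\,\dd t$, where $N_b(t)$ counts the eigenvalues
above $t$. The common block on $V^\perp$ therefore cancels, and the spectra of
the full states are at total variation distance at least $1/12>2/25$. An
estimator as in the statement would give a test with $h\ge2/3$ on
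$\cE_{x(1)}$ and $h\le1/3$ on $\cE_{x(0)}$. This contradicts
Proposition~\ref{prop:interp}.
\end{proof}

\section{Proofs of Theorem~\ref{thm:upper} and Corollary~\ref{cor:rate}}
\label{s:upper}

\begin{lemma}
\label{lem:poly}
For each integer $N\ge1$ there is a real polynomial $f$ of degree less than
$2N$, with $f(0)=0$, such that
\begin{align*}
 |f(x)+x\log x|&\le4x\log\{1+2/(N^2x)\}&&\text{for }0<x\le2,\\
 |f'(\zeta)|&\le C\log(2N)+8e^{4N\sqrt\delta}
 &&\text{for }\zeta\in\C\text{ within distance }\delta\text{ of }[0,2].
\end{align*}
\end{lemma}

\begin{proof}
Let $a=2/N^2$. The relation
$q(2\sin^2\theta)=\{\sin(N\theta)/(N\sin\theta)\}^4$ defines a polynomial $q$
of degree $2N-2$. It satisfies $q(0)=1$ and $0\le q(x)\le\min\{1,(a/x)^2\}$
on $(0,2]$. Define $f$ by
\[
 f''(x)=\frac{q(x)-1}x,\qquad f(0)=0,\qquad f'(2)=-1-\log2 .
\]
The function $f(x)+x\log x$ has second derivative $q(x)/x$, vanishes at $0$,
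and has zero derivative at $2$. Its absolute value is therefore
\[
 \int_0^2\frac{\min(x,t)}tq(t)\,\dd t
 \le2x\left\{\int_0^a\frac{\dd t}{x+t}
 +\int_a^\infty\frac{a^2\,\dd t}{t^2(x+a)}\right\}
 \le4x\log\Bigl(1+\frac ax\Bigr).
\]

Markov's polynomial inequality gives $|q'|\le4N^2$ on $[0,2]$. Hence
$|f''(x)|\le\min\{4N^2,1/x\}$ and $|f'(x)|\le C\log(2N)$ there. A point
$\zeta$ within distance $\delta$ of $[0,2]$ satisfies
$|\zeta|+|\zeta-2|\le2+2\delta\le2\cosh\sqrt{2\delta}$. It thus lies in the
Bernstein ellipse of $[0,2]$ with parameter $e^{\sqrt{2\delta}}$, and
Bernstein's growth inequality gives $|f''(\zeta)|\le4N^2e^{3N\sqrt\delta}$.
Integrate from the nearest point of $[0,2]$ and use
$N^2\delta\le2e^{N\sqrt\delta}$.
\end{proof}

For any $\mu\succeq0$, we continue to write $S(\mu)=-\tr(\mu\log\mu)$.

\begin{lemma}
\label{lem:ustat}
Let $d\ge3$ and $n\ge C_1d^{11/4}$, where $C_1$ is a sufficiently large
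universal constant. There is a function $U$ on $\HH_d^n$ with the following
property. Let $Y_1,\dots,Y_n\in\HH_d$ be independent and identically
distributed, with mean $\mu$ and covariance $\Sigma$ satisfying
\[
 \mu\succeq0,\qquad1\le\tr\mu\le2,\qquad
 \mathsf v(\Sigma)\preceq2dI,\qquad\norm\Sigma\le4d^{3/4}.
\]
Then
\[
 \E\{U(Y_1,\dots,Y_n)-S(\mu)\}^2
 \le C\psi_{n,d}^2+\frac{Cd\norm\Sigma}n
 \left\{\log^2\Bigl(1+\frac nd\Bigr)+\sqrt d\right\}.
\]
\end{lemma}

\begin{proof}
Let $N=\lfloor c_1(n/d)^{1/4}\log d\rfloor$, with a small constant $c_1$ fixed
below. For large $C_1$ we have $1\le N\le n/4$. Write the polynomial of
Lemma~\ref{lem:poly} as $f(x)=\sum_{j\ge1}f_jx^j$, put $F(A)=\tr f(A)$, and
set
\[
 U=\sum_{j\ge1}\frac{f_j}{(n)_j}\sum_{\ne}\tr(Y_{i_1}\cdots Y_{i_j}).
\]
Reversal of the tuples shows that $U$ is real, and $\E U=F(\mu)$. By
Lemma~\ref{lem:poly} and Jensen's inequality over the nonzero eigenvalues
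$\mu_i$,
\[
 |F(\mu)-S(\mu)|\le4\sum_i\mu_i\log\Bigl(1+\frac2{N^2\mu_i}\Bigr)
 \le8\log\Bigl(1+\frac{2d}{N^2}\Bigr)\le C\psi_{n,d}.
\]

For the variance, write $F(\mu+B)=F(\mu)+\sum_{1\le j<2N}F_j(B,\dots,B)$ with
$F_j$ symmetric and $j$-linear. Substituting $Y_i=\mu+(Y_i-\mu)$ gives the
Hoeffding decomposition
\[
 U-F(\mu)=\sum_j\frac1{(n)_j}\sum_{\ne}F_j(Y_{i_1}-\mu,\dots,Y_{i_j}-\mu),
\]
whose terms are orthogonal for different $j$. Let $G$ be the Gaussian model of
$\Sigma$ and let $\widetilde G=\sqrt{2/n}\,G$. Lemma~\ref{lem:wick} and
$(n)_j\ge(n/2)^j$ give
\[
 \Var U=\sum_j\frac{\E|F_j(G,\dots,G)|^2}{(n)_j}
 \le\sum_j\E|F_j(\widetilde G,\dots,\widetilde G)|^2
 =\Var F(\mu+\widetilde G).
\]
The last equality holds because $G$ and $e^{\mathrm i\theta}G$ have the same
law, so the homogeneous terms are centered and orthogonal. The derivative of
$F$ at $A$ in direction $B$ is $\tr\{f'(A)B\}$. The Gaussian Poincar\'e
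inequality now gives
\[
 \Var U\le\frac{2\norm\Sigma}n\E\|f'(\mu+\widetilde G)\|_F^2
 \le\frac{2d\norm\Sigma}n\E\|f'(\mu+\widetilde G)\|^2 .
\]

By the Crouzeix--Palencia theorem \cite{CP2017}, the operator norm of a
polynomial in a matrix is at most $1+\sqrt2$ times the maximum modulus of the
polynomial on the numerical range. The numerical range of $\mu+\widetilde G$
lies within distance $\|\widetilde G\|$ of $[0,2]$. By Lemma~\ref{lem:poly},
\[
 \E\|f'(\mu+\widetilde G)\|^2
 \le C\log^2(2N)+C\,\E\exp\bigl(8N\|\widetilde G\|^{1/2}\bigr).
\]
Lemma~\ref{lem:norm} applies with $\beta^2=Cd$. It gives
$\E(8N\|\widetilde G\|^{1/2})^j\le\{Cc_1(\log d+j)\}^j$ for $j\ge1$, with $C$
independent of $c_1$. Since $(\log d+j)^j/j!\le2^je^{(\log d+j)/2}$, the
exponential moment is at most $2\sqrt d$ when $c_1$ is small enough. Finally,
$\log^2(2N)\le C\{\log^2(1+n/d)+\sqrt d\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
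If $n$ is at most a universal multiple of $d^{11/4}$, then
$\psi_{n,d}\ge c\log d$, and a constant estimator has risk at most
$C\psi_{n,d}^2$. We may therefore assume that $n/d^{11/4}$ exceeds any
prescribed constant. We shall also use
\begin{equation}
 \psi_{n,d}^2\ge c\min\{1,\ d^3/(n\log^4d)\}.
 \label{s:psi}
\end{equation}

(i) Apply Lemma~\ref{lem:ustat} to the shadows. By Lemma~\ref{lem:shadow},
$\mu=\rho$, $\mathsf v(\Sigma)\preceq2dI$ and $\norm\Sigma\le3$. The risk is
at most $C(\psi_{n,d}^2+\varphi_{n,d}^2+d^{3/2}/n)$. By \eqref{s:psi}, the
first term absorbs the third.

(ii) For a $2$-design, outcomes with large density may make $\norm\Sigma$ too
large. We replace their contribution by an upper confidence bound in the
semidefinite order. At the cost of constant factors, assume that three
independent samples of size $n$ are available.

\emph{Step 1: locating the large densities.} Let $\widehat\rho$ be the
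Frobenius projection onto $\Theta_d$ of the mean shadow of the first sample.
Since $\tr Y_z^2\le2d^2$, we have $\E\norm{\widehat\rho-\rho}_F^2\le2d^2/n$.
Put
\[
 \cB=\{z:\tr(\widehat\rho P_z)>d^{-1/4}\}.
\]
By \eqref{s:design} and Markov's inequality, $\nu(\cB)\le2d^{-3/2}$. Except
with probability $2d^{5/2}/n$, we have
$\norm{\widehat\rho-\rho}_F\le d^{-1/4}$, and then $p_\rho\le2d^{3/4}$ outside
$\cB$. Condition on such a first sample.

\emph{Step 2: the confidence bound.} Let $J=\E_\rho\{Y_Z\one_\cB(Z)\}$, and
let $\widehat J$ be the corresponding empirical mean in the second sample.
The matrix $\Gamma=d\int_\cB Y_z^2\,\nu(\dd z)$ is known. It satisfies
$\tr\Gamma\le4d^{3/2}$ and, since $p_\rho\le d$,
$\E_\rho\{Y_Z^2\one_\cB(Z)\}\preceq\Gamma$. Set
\[
 t=n^{-1/2}d^{-1/4},\qquad\Delta=t\Gamma+\frac{\log n}{nt}I,\qquad
 \gamma=\frac{d^{5/4}\log n}{\sqrt n}.
\]
Then $\tr\Delta\le5\gamma$. Our assumption on $n$ gives
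$\gamma\le n^{-1/22}\log n\le1/18$ and $2dt\le1$.

The matrices $X_i=t\{J-Y_{Z_i}\one_\cB(Z_i)\}$ are centered and have norm at
most one. Hence $\E e^{X_i}\preceq I+t^2\Gamma$ and
$\log\E e^{X_i}\preceq t^2\Gamma$. For fixed Hermitian $A$ and random
Hermitian $X$, one has $\E\tr e^{A+X}\le\tr\exp(A+\log\E e^X)$
\cite[Corollary~3.3]{Tropp2012}. Iterating this inequality gives
$\E\tr\exp(\sum_iX_i-nt^2\Gamma)\le d$. By Markov's inequality,
$J-\widehat J\preceq\Delta$ except with probability $d/n$. Since $\tr Y_z=1$,
Hoeffding's inequality gives $\tr(\widehat J-J)\le\gamma$ except with
probability $1/n$. Outside these two exceptional events,
\[
 \mu:=\rho-J+\widehat J+\Delta\succeq\rho,\qquad
 \tr(\mu-\rho)\le6\gamma\le\tfrac13 .
\]

By Weyl's inequality, the sorted eigenvalues of $\mu$ exceed those of $\rho$
by amounts $\delta_i\ge0$ with $\sum_i\delta_i\le6\gamma$. On $[0,2]$, an
increment $\delta_i$ changes $-x\log x$ by an amount between $-2\delta_i$ and
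$-\delta_i\log\delta_i$. Jensen's inequality gives
\[
 |S(\mu)-S(\rho)|\le12\gamma+6\gamma\log\{d/(6\gamma)\}\le C\gamma\log n .
\]

\emph{Step 3: the estimator.} Condition also on such a second sample. From the
third sample form
\[
 Y_i'=Y_{Z_i}\one_{\cB^c}(Z_i)+\widehat J+\Delta .
\]
These matrices have mean $\mu$. By Lemma~\ref{lem:shadow}(i) and Step~1, their
covariance satisfies $\mathsf v(\Sigma)\preceq2dI$ and
\[
 \langle A,\Sigma A\rangle
 \le2d^{3/4}\int\langle A,Y_z\rangle^2\,\nu(\dd z)\le4d^{3/4}\norm A_F^2 .
\]
Let $\widehat S$ be $U(Y_1',\dots,Y_n')$ clipped to $[0,\log d]$. By
Lemma~\ref{lem:ustat} and Step~2, its conditional risk is at most
\[
 C\bigl(\psi_{n,d}^2+d^{9/4}n^{-1}\log^2n+\gamma^2\log^2n\bigr).
\]
The exceptional events add at most $Cd^{5/2}n^{-1}\log^2d$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
All lower bounds follow from Theorem~\ref{thm:lower}, and the upper bound for
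$3$-designs is Theorem~\ref{thm:upper}(i). Let $\nu$ be a $2$-design and let
$\log n\le d^{1/10}$. For $n\le d^{11/4}$, a constant estimator has risk at
most $C\psi_{n,d}^2$. For larger $n$, \eqref{s:psi} gives
\[
 \frac{d^{5/2}\log^4n}n
 \le\min\left\{\frac{\log^4n}{n^{1/11}},\ \frac{d^{29/10}}n\right\}
 \le C\psi_{n,d}^2 .
\]
Finally, take $n=\lceil Ld^3/\log^4d\rceil$. Both terms in
Theorem~\ref{thm:upper}(ii) tend to zero as $L\to\infty$, uniformly in
$d\ge3$. This gives the upper bound on the sample size.
\end{proof}

\end{document}
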